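# Operator splitting in $\sqrt n\,\log(1/\varepsilon)$ rounds: an averaged Newton method and a nearly matching lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $\log^{3/2}n$, how many rounds of proximal evaluations are needed to solve an affinely constrained, block-separable convex problem in $n$ variables. We give a primal-dual method that uses one linear solve and one parallel round of variable-metric proximal evaluations per iteration. Its last iterate converges globally at the rate $(1-c/\sqrt n)^k$, where $c$ is an absolute constant. It needs no smoothness, strong convexity, semismoothness, error bound, interior point or barrier, and it applies to arbitrary maximal monotone operators. Conversely, every randomized method making polynomially many such evaluations needs $\Omega(\sqrt n\log(1/\varepsilon)/\log^{3/2}n)$ rounds, even to intersect two compact convex sets.

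## 1. Introduction

Consider
$$\min\ f(x)=\sum_i f_i(x^i)\quad\text{subject to}\quad Ax=b, \tag{1}$$
where $x^i\in\mathbb R^{n_i}$, $n=\sum_i n_i$, each $f_i$ is proper, closed and convex, and $A$ has full row rank.

Luo [1] discretized an exponentially convergent primal-dual flow for (1). The resulting method has an arbitrarily fast nonergodic linear rate for every convex $f$. However, each step requires the exact solution of a nonlinear equation, computed by semismooth Newton iterations whose number is not bounded. The theory of semismooth Newton augmented Lagrangian methods [2] has the same gap. We ask:

> What linear rate is possible for general convex problems when every Newton step and every round of proximal evaluations is counted?

### 1.1 The model

We treat the more general inclusion
$$-A^\top\lambda\in T(x),\qquad Ax=b, \tag{2}$$
where $T=\prod_iT_i$ and each $T_i$ is maximal monotone on $\mathbb R^{n_i}$. For $T=\partial f$, this is the KKT system of (1). Our only assumption is that (2) has a solution with
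$$|x^*|\le R,\qquad |A^\top\lambda^*|\le R,$$
for a given $R>0$. When $Ax=b$, we measure accuracy by the usual KKT residual
$$\operatorname{res}(x,\lambda)=\big|x-(I+T)^{-1}(x-A^\top\lambda)\big|.$$

Call a square matrix $H$ *positive* if $H+H^\top\succ0$. A *call* to block $i$ submits a positive $H$ and a vector $w$, and returns $(H+T_i)^{-1}(w)$. For $T_i=\partial f_i$ and symmetric $H$, this is the variable-metric proximal step
$$\operatorname*{argmin}_y\ f_i(y)+\tfrac12\langle Hy,y\rangle-\langle w,y\rangle .$$
For $n_i=1$ it is an ordinary scalar proximal step.

A *round* is a batch of calls, all chosen before any of them is answered. A *splitting algorithm* knows $A,b,R$ and accesses $T$ only through calls. It may use randomness and unlimited computation between rounds. Douglas–Rachford splitting, proximal ADMM and PDHG are examples, with any acceleration and any adaptive blockwise preconditioning.

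### 1.2 Results

Put $\nu=\sum_i n_i^2$.

**Theorem 1 (upper bound).** *There is an absolute constant $c>0$ with the following property. For any $\zeta\in(0,\frac12)$, with probability at least $1-\zeta$, the algorithm of Section 2 satisfies*
$$Ax_k=b,\qquad \operatorname{res}(x_k,\lambda_k)\le 8R\Big(1-\frac c{\sqrt n}\Big)^k\qquad\text{for all }k\ge0 .$$
*Iteration $k$ solves one linear system involving $A$. It uses one round, with $O(\nu\log((k+1)/\zeta))$ calls per block. Moreover:*

*(a) If $T=\partial f$, all calls use symmetric matrices, and $y_k=\operatorname{prox}_f(x_k-A^\top\lambda_k)$ satisfies*
$$|Ay_k-b|\le\|A\|\operatorname{res}(x_k,\lambda_k),\qquad |f(y_k)-f(x^*)|\le21R\operatorname{res}(x_k,\lambda_k).$$

*(b) If all $n_i=1$, the algorithm can be made deterministic, with $O(\sqrt{n\log 2n})$ calls per block in each round.*

**Theorem 2 (lower bound).** *There is an absolute constant $c>0$ with the following property. Let $n=2d$, $2^{-n}\le\varepsilon\le n^{-4}$, $q\ge1$ and $\log(nq)\le cn$. Consider a splitting algorithm that makes at most $q$ calls in at most*
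$$c\,\sqrt{\frac n{\log(nq)}}\ \frac{\log(1/\varepsilon)}{\log n}$$
*rounds. There is an instance of (1) on which it outputs a pair with $Ax=b$ and $\operatorname{res}(x,\lambda)\le\varepsilon R$ with probability less than $1/2$. In this instance $f_1,f_2$ are indicators of compact convex subsets of $\mathbb R^d$, and the constraint is $x^1=x^2$.*

Thus, for $\varepsilon$ in this range and polynomially many calls, the optimal number of rounds lies between
$$\Omega\!\left(\frac{\sqrt n\,\log(1/\varepsilon)}{\log^{3/2}n}\right)\qquad\text{and}\qquad O\big(\sqrt n\,\log(1/\varepsilon)\big).$$

### 1.3 Previous results

- **Splitting and semismooth Newton methods.** For general nonexpansive fixed-point iterations, the optimal dimension-free residual rate is $O(1/k)$ [3]. Known linear rates for splitting methods use strong convexity or error bounds, with instance-dependent constants [4, 5]. The fast Newton rates in [1, 2] are local.

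- **Cutting-plane methods.** These give $\log(1/\varepsilon)$ complexity for general convex and monotone problems, with about $n\log(1/\varepsilon)$ sequential oracle calls at best [6, 7]. See [8] for a recent resolvent-based ellipsoid method. To my knowledge, the best previous bounds on rounds at high accuracy in this generality were linear in $n$.

- **Barrier methods.** Interior-point methods take $O(\sqrt\vartheta\log(1/\varepsilon))$ Newton steps, given derivatives of a $\vartheta$-self-concordant barrier [9]. The universal barrier has $\vartheta=O(n)$, but its derivatives are not supplied by a proximal oracle. The framework of [10] allows a general monotone operator alongside a barrier, and keeps that operator unlinearized in each subproblem. The same iteration bound was recently proved for a smoothing Newton method on symmetric cones [11], again using a barrier.

- **Lower bounds.** Parallel lower bounds are known for local oracles [12, 13], and lower bounds in high dimension are known for Euclidean proximal oracles [14]. These do not cover calls in arbitrary metrics.

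Theorem 1 attains the interior-point iteration count from resolvents alone, for all maximal monotone operators. Theorem 2 shows that both factors, $\sqrt n$ and $\log(1/\varepsilon)$, are needed in this model.

**Borrowed ideas.** The exponentially vanishing regularization follows [1], and the short-step scheme follows [9]. Smoothing a projection by convolution appears in [16]. Our metric update resembles the moment matching of expectation propagation [17]. The lower bound combines the odd/even chain of [14, 15] with a version of the "wall" of [13].

**Scope.** We work in exact real arithmetic and do not optimize constants. With a single block, one call can be essentially as hard as (2), so the model is of interest for two or more blocks. Theorem 2 is an oracle bound. It says nothing about explicitly given linear programs.

## 2. The algorithm

Throughout, $\xi\sim\mathcal N(0,I_n)$ and $\|X\|_{L^2}=(\mathbb E|X|^2)^{1/2}$. For $\mu\in(0,1]$, let $T^\mu$ be the operator with graph
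$$\Gamma_\mu=\Big\{\big(x-\tfrac\mu2(x-s),\ s+\tfrac\mu2(x-s)\big):s\in T(x)\Big\}.$$
We will see in Section 3 that $T^\mu$ is maximal monotone and that $T^1=I$.

A resolvent of $T^\mu$ costs one resolvent of $T$. Indeed, given a positive $H$, put
$$H_1=(1-\tfrac\mu2)H+\tfrac\mu2I,\qquad H_2=\tfrac\mu2H+(1-\tfrac\mu2)I.$$
Evaluating $(H+T^\mu)^{-1}(w)$ amounts to solving $H_1x+H_2s=w$ with $s\in T(x)$. This is a resolvent of $T$ with matrix $H_2^{-1}H_1=H_1H_2^{-1}$. That matrix is positive because $\langle H_1y,H_2y\rangle>0$ for $y\neq0$. It is block diagonal, or symmetric, whenever $H$ is.

Let $\delta\in(0,\frac18]$ be the absolute constant from Lemma 4 below, and set
$$\alpha=\frac{\delta}{500\sqrt n},\qquad \mu_k=(1-\alpha)^{2k},\qquad h_k=R\sqrt{\mu_k/n}.$$

**Initialization.** Set $M_0=I$, $\lambda_0=-(AA^\top)^{-1}b$ and $x_0=-A^\top\lambda_0$.

**Iteration $k$.** Write $S=\frac12(M_k+M_k^\top)$, $w=M_k^\top x_k-A^\top\lambda_k$ and $\mathcal R=(M_k^\top+T^{\mu_k})^{-1}$. Define
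$$\phi_k(u)=h_k^{-1}S^{1/2}\big(\mathcal R(w+2h_kS^{1/2}u)-x_k\big)-u. \tag{3}$$

1. Using one round of calls (Section 5), compute a vector $\hat a$ and a block-diagonal matrix $\hat J$ with
$$|\hat a-\mathbb E\phi_k(\xi)|^2+\|\hat J-\mathbb E\,\phi_k(\xi)\xi^\top\|_F^2\le\delta^4. \tag{4}$$

2. Set
$$\bar x=x_k+h_kS^{-1/2}\hat a,\qquad P=\tfrac12S^{-1/2}(I+\hat J)S^{-1/2},\qquad M_{k+1}=P^{-1}-M_k^\top.$$

3. Solve
$$\begin{pmatrix}M_{k+1}&A^\top\\A&0\end{pmatrix}\begin{pmatrix}x_{k+1}\\ \lambda_{k+1}\end{pmatrix}=\begin{pmatrix}P^{-1}\bar x-w\\ b\end{pmatrix}. \tag{5}$$

All matrices $M_k$ are block diagonal.

With exact moments, $\bar x$ and $P$ are the averages of $\mathcal R$ and of its Jacobian over a Gaussian distribution centered at $w$. So (5) is the semismooth Newton step for
$$x=\mathcal R(M_k^\top x-A^\top\lambda),\qquad Ax=b,$$
with the value and the Jacobian of $\mathcal R$ replaced by their averages. The averaged Jacobian also determines the next metric.

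## 3. Charts and Gaussian moments

### 3.1 Charts

Identify a pair $(x,s)$ with $(z,r)=(\frac{x+s}2,\frac{x-s}2)$. Norms on $\mathbb R^{2n}$ refer to these coordinates. Put
$$Q(z,r)=|z|^2-|r|^2=\langle x,s\rangle .$$
Minty's theorem [18] says that a subset of $\mathbb R^{2n}$ is maximal monotone exactly when it is $\{(z,N(z)):z\in\mathbb R^n\}$ for a nonexpansive (that is, 1-Lipschitz) map $N$. Let $N$ be this map for $T$. Then
$$(I+T)^{-1}(2z)=z+N(z),\qquad \Gamma_\mu=\{(z,(1-\mu)N(z)):z\in\mathbb R^n\}.$$
In particular, $\Gamma_\mu$ is maximal monotone and $T^1=I$.

The linear conditions in (2) define the affine space
$$\mathcal P=\{(x,s):Ax=b,\ s\in\operatorname{range}A^\top\}.$$
It has dimension $n$, and $Q(p-p')=0$ for all $p,p'\in\mathcal P$. The solution gives a point $p^*=(z^*,r^*)\in\mathcal P$ with $r^*=N(z^*)$ and $|r^*|\le R$. The residual at $(z,r)\in\mathcal P$ equals $|r-N(z)|$.

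A *chart* with origin $p$ and scale $h>0$ is a map
$$\Psi(u,v)=p+hG(u,v),$$
where $G$ is linear and $Q(G(u,v))=|u|^2-|v|^2$. A chart is a bijection that multiplies $Q$ of differences by $h^2$, so it preserves maximal monotonicity. By Minty's theorem,
$$\Gamma_\mu=\{\Psi(u,\phi(u)):u\in\mathbb R^n\}$$
for a unique nonexpansive $\phi$. We say that $\phi$ *represents* $\Gamma_\mu$ in $\Psi$.

Given $p=(x_p,s_p)$ and a positive $M$ with symmetric part $S$, define $\Psi[p,M,h]$ by
$$x=x_p+hS^{-1/2}(u+v),\qquad s=s_p+h\big(MS^{-1/2}u-M^\top S^{-1/2}v\big).$$
Direct expansion gives
$$\langle x-x_p,s-s_p\rangle=h^2(|u|^2-|v|^2),\qquad M^\top(x-x_p)+s-s_p=2hS^{1/2}u. \tag{6}$$
Hence this is a chart. Its plane $\{v=0\}$ is $\{s-s_p=M(x-x_p)\}$.

Put $s_k=-A^\top\lambda_k$ and $p_k=(x_k,s_k)$. By (6), the map $\phi_k$ in (3) represents $\Gamma_{\mu_k}$ in $\Psi[p_k,M_k,h_k]$.

### 3.2 Moments

For a nonexpansive $\phi$, put
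$$a=\mathbb E\phi(\xi),\qquad J=\mathbb E\,\phi(\xi)\xi^\top,\qquad \rho=\phi(\xi)-a-J\xi,\qquad\bar\phi(u)=\mathbb E\phi(\xi+u).$$
Then $\mathbb E\rho=0$ and $\mathbb E\rho\,\xi^\top=0$. Our measure of centrality is the seminorm
$$\Delta(\phi)=\Big(\tfrac32|a|^2+\|J\|_F^2\Big)^{1/2}.$$

For example, the graph of the normal cone of $\mathbb R_+$ is represented in $\Psi[p,M,h]$ by a translate of $|u|$. The condition $\Delta=0$ then gives $x_p|s_p|=2h^2/\pi$, which is the central path equation of linear programming.

Since $1,\xi_1,\dots,\xi_n$ are orthonormal, Bessel's inequality gives
$$|\mathbb EX|^2+\|\mathbb E X\xi^\top\|_F^2\le\mathbb E|X|^2 \tag{7}$$
for every square-integrable random vector $X$.

**Lemma 3.** *For every nonexpansive $\phi$, all $u,t\in\mathbb R^n$ and every $\Theta\in\mathbb R^{n\times n}$:*

*(i) $|\bar\phi(u)-a-Ju|\le\frac12|u|^2$;*

*(ii) $|\phi(t)-\bar\phi(u)|^2\le|t-u|^2+n$;*

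*(iii) $\mathbb E|\Theta^\top\rho|^2\le\frac12\|\Theta\|_F^2$.*

*Proof.* (i) Differentiating the Gaussian density gives $\nabla\bar\phi(u)=\mathbb E\,\phi(\xi+u)\xi^\top$. By (7),
$$\|\nabla\bar\phi(u)-J\|_F\le\|\phi(\xi+u)-\phi(\xi)\|_{L^2}\le|u|.$$
Integrate along the segment from $0$ to $u$.

(ii) By Jensen's inequality and nonexpansiveness, the left side is at most $\mathbb E|t-u-\xi|^2$.

(iii) For a vector $y$, the function $g=\langle y,\phi\rangle$ is $|y|$-Lipschitz. Let $g=\sum_jg_j$ be its Hermite expansion, with $g_j$ of degree $j$. The standard identity $\sum_jj\,\mathbb Eg_j^2=\mathbb E|\nabla g|^2$ gives
$$\mathbb E\langle y,\rho\rangle^2=\sum_{j\ge2}\mathbb Eg_j^2\le\tfrac12|y|^2.$$
Sum over the columns $y$ of $\Theta$. ∎

The factor $\frac12$ in (iii) produces the contraction below. It takes the place of self-concordance.

## 4. Convergence

In this section we assume that (4) holds at each iteration.

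### 4.1 One Newton step improves centrality

**Lemma 4.** *There is an absolute constant $\delta\in(0,\frac18]$ such that the following holds. Suppose that $M_k$ is positive, $p_k\in\mathcal P$ and $\Delta(\phi_k)\le\delta$. Then iteration $k$ is well defined, $M_{k+1}$ is positive, and $p_{k+1}\in\mathcal P$. The map $\phi^+$ representing $\Gamma_{\mu_k}$ in $\Psi[p_{k+1},M_{k+1},h_k]$ satisfies $\Delta(\phi^+)\le0.9\,\delta$.*

*Proof.* Write $\phi=\phi_k$ and $\Theta=\hat J$, and work in the coordinates of $\Psi[p_k,M_k,h_k]$. The symbol $O(\delta^j)$ denotes a quantity whose $L^2$ norm is at most an absolute constant times $\delta^j$. By (4), $|\hat a|\le2\delta$ and $\|\Theta\|_F\le2\delta\le\frac14$. In particular, $P$ is invertible.

*Step 1: the new chart.* By (6), the plane $\{v=\hat a+\Theta u\}$ is
$$\{x=\bar x+P(M_k^\top x+s-w)\}=\{s=M_{k+1}x-P^{-1}\bar x+w\}.$$
Since $\|\Theta\|<1$, the form $Q$ is positive on nonzero directions of this plane. Hence $M_{k+1}$ is positive, and (5) has a unique solution. This solution $p_{k+1}$ is the intersection of the plane with $\mathcal P$.

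Let $(u_0,v_0)$ be the coordinates of $p_{k+1}$. Then $v_0=\hat a+\Theta u_0$. Also $|u_0|=|v_0|$, because $Q(p_{k+1}-p_k)=0$. Therefore
$$u_0=O(\delta),\qquad v_0=a+O(\delta^2),\qquad|u_0|=|a|+O(\delta^2). \tag{8}$$

Introduce coordinates $(u',v')$ by
$$u=u_0+\tilde u+\Theta^\top\tilde v,\qquad v=v_0+\Theta\tilde u+\tilde v,$$
where $\tilde u=(I-\Theta^\top\Theta)^{-1/2}u'$ and $\tilde v=(I-\Theta\Theta^\top)^{-1/2}v'$. Expansion gives $|u-u_0|^2-|v-v_0|^2=|u'|^2-|v'|^2$, so these coordinates form a chart.

This chart has the same origin, scale and plane $\{v'=0\}$ as $\Psi[p_{k+1},M_{k+1},h_k]$. The transition between the two charts preserves that plane and its $Q$-orthogonal complement. It therefore acts by separate orthogonal maps on $u'$ and $v'$, which do not change $\Delta$. So we may take $\phi^+$ to be the representation in the coordinates $(u',v')$.

*Step 2: comparing the two representations.* Put
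$$\tilde\xi=(I-\Theta^\top\Theta)^{-1/2}\xi,\qquad\psi=(I-\Theta\Theta^\top)^{-1/2}\phi^+(\xi).$$
We have $\|(I-\Theta^\top\Theta)^{-1/2}-I\|_F\le\|\Theta\|_F^2$, so $\tilde\xi=\xi+O(\delta^2)$. The point with new coordinates $(\xi,\phi^+(\xi))$ lies on $\Gamma_{\mu_k}$. In the old coordinates this says
$$v_0+\Theta\tilde\xi+\psi=\phi(\xi+D),\qquad D=u_0+(\tilde\xi-\xi)+\Theta^\top\psi .$$
Let $e=\phi(\xi+D)-\phi(\xi)$, so that $|e|\le|D|$. Substituting $\phi(\xi)=a+J\xi+\rho$ and using (4) and (8), we get
$$\psi=\rho+e+O(\delta^2). \tag{9}$$
Hence $D=u_0+\Theta^\top\rho+\Theta^\top e+O(\delta^2)$. By Lemma 3(iii),
$$\|D\|_{L^2}\le O(\delta)+\tfrac14\|D\|_{L^2}.$$
The norm is finite because $\phi^+$ is Lipschitz. Thus $D$ and $e$ are $O(\delta)$, and
$$D=u_0+\Theta^\top\rho+O(\delta^2). \tag{10}$$

*Step 3: the new moments.* Let $a^+,J^+$ be the moments of $\phi^+$. They are obtained from those of $\psi$ by applying $(I-\Theta\Theta^\top)^{1/2}$, which has norm at most $1$. Both moments of $\rho$ vanish. So (7), (9), (10) and Lemma 3(iii) give
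$$\begin{aligned}|a^+|^2+\|J^+\|_F^2&\le\|D\|_{L^2}^2+O(\delta^3)\\&=|u_0|^2+\mathbb E|\Theta^\top\rho|^2+O(\delta^3)\\&\le|a|^2+\tfrac12\|J\|_F^2+O(\delta^3).\end{aligned}$$
For the mean alone, Lemma 3(i), Lemma 3(iii) and (10) give
$$|\mathbb Ee|\le|\bar\phi(u_0)-a|+\|D-u_0\|_{L^2}\le\tfrac1{\sqrt2}\|J\|_F+O(\delta^2).$$
So $|a^+|^2\le\frac12\|J\|_F^2+O(\delta^3)$. Adding half of this inequality to the previous one yields
$$\Delta(\phi^+)^2\le|a|^2+\tfrac34\|J\|_F^2+C\delta^3\le\tfrac34\delta^2+C\delta^3,$$
with $C$ absolute. Choose $\delta$ so that $C\delta\le0.06$. ∎

### 4.2 Centrality controls the metric and the residual

Write $G=[G_1\ G_2]$ for the two blocks of $n$ columns of $G$.

**Lemma 5.** *Let $\Psi=p+hG$ be a chart with $p=(z,r)\in\mathcal P$ and $h=R\sqrt{\mu/n}$. Let $\phi$ represent $\Gamma_\mu$ in $\Psi$, and suppose $\Delta(\phi)\le\frac14$. Write*
$$W_u=\Psi(\xi+u,\phi(\xi+u))=(Z_u,(1-\mu)Y_u),\qquad Y_u=N(Z_u).$$
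*Then:*

*(i) $\|G\|=\|G^{-1}\|\le4/\sqrt\mu$;*

*(ii) $\|Y_0\|_{L^2}\le3R$ and $|z-z^*|=|r-r^*|\le5R$;*

*(iii) $|r-N(z)|\le8R\sqrt\mu$.*

*Proof.* Put $\kappa=1-\mu$, so that $1-\kappa^2\ge\mu$.

(i) Computing $Q$ in both coordinate systems gives
$$\mu|Z_u-Z_0|^2\le Q(W_u-W_0)\le h^2|u|^2.$$
Consequently,
$$|Y_u-Y_0|\le h|u|/\sqrt\mu,\qquad|W_u-W_0|\le h|u|\sqrt{2/\mu}. \tag{11}$$
Now $\mathbb E(W_u-W_0)=hG(u,\bar\phi(u)-a)$. Letting $u\to0$ along rays gives $\|G_1+G_2J\|\le\sqrt{2/\mu}$.

Let $\Sigma=\operatorname{diag}(I,-I)$. From $G^\top\Sigma G=\Sigma$ we obtain
$$\|G_1\|\ge1,\qquad G^{-1}=\Sigma G^\top\Sigma,\qquad G_1G_1^\top-G_2G_2^\top=\Sigma.$$
So $\|G^{-1}\|=\|G\|$ and $\|G_2\|\le\sqrt2\|G_1\|$. Since $\|J\|\le\frac14$,
$$\|G\|\le\sqrt3\,\|G_1\|\le\frac{\sqrt{6/\mu}}{1-\sqrt2/4}\le\frac4{\sqrt\mu}.$$

(ii) By Lemma 3(i),
$$|\bar\phi(u)|\le\tfrac12\quad\text{whenever }|u|\le\tfrac12. \tag{12}$$
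In the chart, $\mathcal P$ is an $n$-dimensional linear subspace on which $|u|=|v|$. It therefore equals $\{u=Uv\}$ for an orthogonal $U$. By (12) and Brouwer's theorem, some $u$ with $|u|\le\frac12$ satisfies $u=U\bar\phi(u)$.

For this $u$ we have $\mathbb EW_u\in\mathcal P$, so $Q(\mathbb EW_u-p^*)=0$. Hence
$$\mathbb EQ(W_u-p^*)=\mathbb EQ(W_u-\mathbb EW_u)\le h^2n=\mu R^2.$$
On the other hand, $|Z_u-z^*|\ge|Y_u-r^*|$, so
$$Q(W_u-p^*)\ge|Y_u-r^*|^2-|\kappa Y_u-r^*|^2\ge\mu\big(|Y_u|^2-2R|Y_u|\big).$$
Together these give $\|Y_u\|_{L^2}\le(1+\sqrt2)R$. By (11), $\|Y_0\|_{L^2}\le(\frac32+\sqrt2)R\le3R$.

Since $p=\mathbb EW_0-hG(0,a)$, part (i) gives $|r|\le3R+R/\sqrt n\le4R$. Finally, $|z-z^*|=|r-r^*|$ because $p,p^*\in\mathcal P$.

(iii) We first show that
$$|\phi(t)|^2\le|t|^2+\tfrac94n\quad\text{for all }t. \tag{13}$$
Apply Lemma 3(ii) and (12). If $|t|\le\frac12$, take $u=t$ to get $|\phi(t)|\le\sqrt n+\frac12\le\frac32\sqrt n$. Otherwise take $u=t/(2|t|)$ and put $l=|t|-\frac12$. Then
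$$|\phi(t)|^2\le\big(\sqrt{l^2+n}+\tfrac12\big)^2\le(l+\tfrac12)^2+n+\sqrt n.$$
This proves (13).

The point $(z,\kappa N(z))\in\Gamma_\mu$ equals $\Psi(t,\phi(t))$ for some $t$. Evaluating $Q$ on its difference from $p$ gives
$$|\kappa N(z)-r|^2=h^2\big(|\phi(t)|^2-|t|^2\big)\le\tfrac94\mu R^2.$$
Also $|N(z)|\le|r^*|+|z-z^*|\le6R$. Therefore
$$|r-N(z)|\le\tfrac32R\sqrt\mu+6\mu R\le8R\sqrt\mu.\qquad∎$$

### 4.3 The induction

We prove that $M_k$ is positive, $p_k\in\mathcal P$ and $\Delta(\phi_k)\le\delta$ for all $k$. At $k=0$ we have $T^{\mu_0}=I$ and $x_0=s_0$, so $\phi_0=0$.

Assume the claim at $k$, and write $\mu=\mu_k$ and $h=h_k$. By Lemma 4, the chart $\Psi=\Psi[p_{k+1},M_{k+1},h]$ represents $\Gamma_\mu$ by a map $\phi^+$ with $\Delta(\phi^+)\le0.9\delta$. So Lemma 5 applies to this chart.

*Changing $\mu$.* Let $\phi'$ represent $\Gamma_{\mu_{k+1}}$ in the same chart. The point $(Z_0,(1-\mu_{k+1})Y_0)$ lies on $\Gamma_{\mu_{k+1}}$, at distance at most $2\alpha\mu|Y_0|$ from $W_0$. Its chart coordinates are therefore $(\xi+d_1,\phi^+(\xi)+d_2)$, where
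$$|(d_1,d_2)|\le2\alpha\mu\,h^{-1}\|G^{-1}\|\,|Y_0|.$$
Since $\phi'$ is nonexpansive, $|\phi'(\xi)-\phi^+(\xi)|\le|d_1|+|d_2|$. By Lemma 5,
$$\|\phi'(\xi)-\phi^+(\xi)\|_{L^2}\le\sqrt2\cdot\frac{2\alpha\mu}h\cdot\frac4{\sqrt\mu}\cdot3R\le34\,\alpha\sqrt n .$$

*Changing $h$.* Since $h_{k+1}=(1-\alpha)h$, we have $(1-\alpha)\phi_{k+1}(u)=\phi'((1-\alpha)u)$. Thus
$$\|(1-\alpha)\phi_{k+1}(\xi)-\phi^+(\xi)\|_{L^2}\le35\,\alpha\sqrt n .$$
By (7),
$$(1-\alpha)\Delta(\phi_{k+1})\le0.9\,\delta+43\,\alpha\sqrt n=0.986\,\delta\le(1-\alpha)\delta .$$
This closes the induction. Lemma 5(iii) now gives
$$\operatorname{res}(x_k,\lambda_k)\le8R(1-\alpha)^k.$$

## 5. Computing the moments and completing Theorem 1

**General blocks.** The map $\phi_k$ is a product of nonexpansive block maps $\phi^i(u^i)$, so its moment $J$ is block diagonal. One call to block $i$ yields the unbiased sample $(\phi^i(\xi^i),\ \phi^i(\xi^i)\xi^{i\top})$ of that block's moments.

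Given $\Delta(\phi_k)\le\delta$, Lemma 3(ii) applied to the block gives $|\phi^i(\xi^i)|^2\le2|\xi^i|^2+3n_i$. The second moment of the sample is therefore at most
$$\mathbb E\big(2|\xi^i|^2+3n_i\big)\big(1+|\xi^i|^2\big)=5n_i^2+9n_i\le14n_i^2 .$$
By Chebyshev's inequality, an average of $O(\nu)$ samples is within $\delta^2/3$ of $(a,J)$ with probability at least $3/4$.

Let $\zeta_k=\zeta/((k+1)(k+2))$, and form $O(\log(1/\zeta_k))$ independent averages. By Hoeffding's inequality, with probability at least $1-\zeta_k$ more than half of them are within $\delta^2/3$ of $(a,J)$. In that event, some average is within $2\delta^2/3$ of more than half of the averages, and any such average satisfies (4). We select one.

All these calls form one round. Since $\sum_k\zeta_k=\zeta$, the main assertion of Theorem 1 follows with $c=\delta/500$.

**Proof of (a).** We have
$$(I+T^\mu)^{-1}=(1-\mu)\operatorname{prox}_f+\mu\operatorname{prox}_{|\cdot|^2/2}.$$
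A convex combination of proximal maps is a proximal map [19], so $T^\mu$ is a subdifferential. If $M_k$ is symmetric, then $\mathcal R$ is the gradient of a convex function, and $J=\mathbb E\nabla\phi_k(\xi)$ is symmetric. Replacing $\hat J$ by its symmetric part preserves (4) and makes $M_{k+1}$ symmetric.

Now drop the index $k$. We have $|x-y|=\operatorname{res}(x,\lambda)$, which gives the feasibility bound. By Lemma 5(ii), $|x-x^*|\le10R$ and $|s|\le11R$. Put $s^*=-A^\top\lambda^*$. We have $s^*\in\partial f(x^*)$ and $s+x-y\in\partial f(y)$. Both $s$ and $s^*$ are orthogonal to $x-x^*$. Hence
$$\langle s^*,y-x\rangle\le f(y)-f(x^*)\le\langle x-y,\ x-x^*-s\rangle-|x-y|^2.$$
This gives the objective bound.

**Proof of (b).** Let $\pi$ round each coordinate to the nearest point of a finite grid of mesh $\delta^2/\sqrt n$ covering $[-C\sqrt{\log2n},C\sqrt{\log2n}]$. For a sufficiently large absolute $C$, we have $\mathbb E|\xi-\pi(\xi)|^2\le\delta^4$. By (7), the moments of $\phi_k(\pi(\xi))$ satisfy (4). They are explicit weighted sums of the values of each $\phi^i$ at $O(\sqrt{n\log2n})$ grid points. ∎

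**Remark (closed forms).** For linear programs, and for the $\ell_1$–$\ell_2$ problem of [1], each $\phi^i$ is piecewise affine with at most three pieces. Its moments are then explicit in terms of the normal density and distribution function. An iteration costs $O(n)$ scalar evaluations and one solve with $AM_{k+1}^{-1}A^\top$, where $M_{k+1}$ is diagonal.

**Remark (unknown $R$).** To reach residual $\eta\le\frac12$, try the radii $\eta^{-2^j}$ for $j=0,1,\dots$. Run trial $j$ for $O(2^j\sqrt n\log(1/\eta))$ iterations and test the residual, abandoning the trial if a step is undefined. The total is $O(\sqrt n\log((1+R)/\eta))$ rounds.

## 6. Proof of Theorem 2

The notation in this section is independent of Sections 2–5. We write $B$ for the closed unit ball and $\sigma_F(y)=\max_{x\in F}\langle y,x\rangle$. For the indicator of a compact convex set $F$, the answer to a call $(H,w)$ is the unique $x$ satisfying
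$$x\in F,\qquad\sigma_F(w-Hx)\le\langle w-Hx,x\rangle. \tag{14}$$

We build a random pair of sets in $m$ nested stages, each of which costs $L$ rounds. Let $K=2L+1$ be the largest odd integer with $512K^2\log(20qd)\le d$. If $c$ is small enough, then $K\ge3$. Put
$$\gamma=\frac1{8K},\qquad m=\Big\lfloor\frac{\log(1/\varepsilon)}{4\log d}\Big\rfloor,\qquad p_0=\frac1{10q}.$$
The assumptions on $\varepsilon$ give $1\le m\le d/2$. It suffices to show that $mL$ rounds are not enough.

### 6.1 One stage

Let $v_1,\dots,v_K$ be uniformly random orthonormal vectors in a space of dimension at least $d/2$. Let $\Pi_t$ be the orthogonal projector onto $\{v_1,\dots,v_t\}^\perp$.

For $v$ uniform on the unit sphere of $\mathbb R^l$ and a unit vector $e$, we have $\Pr(|\langle v,e\rangle|>\gamma)\le2\exp(-l\gamma^2/2)$ [20, Lemma 2.2]. The range of $\Pi_t$ has dimension at least $d/4$, and $2K\exp(-d\gamma^2/8)\le p_0$. So, conditionally on $v_1,\dots,v_t$, every fixed vector $y$ satisfies
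$$|\langle y,v_j\rangle|\le\gamma|\Pi_ty|\quad\text{for all }t<j\le K \tag{15}$$
with probability at least $1-p_0$.

Define the affine functions
$$g_1(x)=1-\langle x,v_1\rangle,\qquad g_j(x)=\langle x,v_{j-1}-v_j\rangle\quad(2\le j\le K),\qquad g_{K+1}(x)=\langle x,v_K\rangle.$$
They sum to $1$. For $i=1,2$, put
$$B_t=\operatorname{conv}\big(B\cup\{2Kv_1,\dots,2Kv_t\}\big),$$
$$C_i(t,t')=\{x\in B_t:\ g_j(x)\le2\gamma\ \text{ for all }j\le t'\text{ with }j\equiv i\ (\mathrm{mod}\ 2)\}.$$
We use an outer set $C_i=C_i(K,K-1)$ and an inner set $D_i=C_i(K,K+1)\subseteq C_i$. These are nonempty, since $v_1\in D_1$ and $0\in D_2$. Finally, set
$$\ell=\sum_{j\text{ odd}}g_j-\tfrac12,\qquad x^\circ=v_1+\dots+v_{K-1}+\tfrac12v_K.$$

**Lemma 6.** *We have $|\nabla\ell|=\sqrt K$ and $\ell(x^\circ)=0$. Also $\ell\le-\frac14$ on $D_1$, $\ell\ge\frac14$ on $D_2$, and $x^\circ+\gamma B\subseteq C_1\cap C_2$.*

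*Proof.* Each $v_j$ occurs in exactly one odd-indexed $g$, so $|\nabla\ell|=\sqrt K$. On $D_1$ the odd-indexed functions sum to at most $2\gamma K=\frac14$. On $D_2$ the even-indexed functions do.

We have $g_j(x^\circ)=0$ for $j<K$, and $g_K(x^\circ)=g_{K+1}(x^\circ)=\frac12$. Hence $\ell(x^\circ)=0$. Since $2x^\circ\in B_K$ and $B\subseteq B_K$, we have $x^\circ+\frac12B\subseteq B_K$. On $x^\circ+\gamma B$, each $g_j$ with $j<K$ is at most $\sqrt2\gamma$. ∎

The next lemma shows that $C_i(t,t)$, which depends only on $v_1,\dots,v_t$, can stand in for any set between $D_i$ and $C_i$.

**Lemma 7.** *Let $1\le t\le K-1$ with $t\equiv i\pmod2$, and condition on $v_1,\dots,v_t$. Fix $x\in C_i(t,t)$ and a vector $y$. With probability at least $1-2p_0$,*
$$x\in D_i\qquad\text{and}\qquad\sigma_{C_i}(y)\le\sigma_{C_i(t,t)}(y).$$

*Proof.* Since $x\in B_t$, we have $|\Pi_tx|\le1$. If (15) holds for $x$, then $|\langle x,v_j\rangle|\le\gamma$ for all $j>t$. The constraints of $D_i$ that remain to be checked have $j\ge t+2$. They involve only these inner products, so they hold.

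The interior of $B_t$ contains a point that satisfies the affine constraints of $C_i(t,t)$ strictly: take $(1-\gamma)v_1$ for $i=1$ and $0$ for $i=2$. By Lagrange duality, there are multipliers $\theta_j\ge0$ with
$$\sigma_{C_i(t,t)}(y)=\max_{B_t}\Lambda,\qquad\Lambda(x')=\langle y,x'\rangle-\sum_{j\le t,\ j\equiv i}\theta_j\big(g_j(x')-2\gamma\big).$$
The vector $y'=\nabla\Lambda$ is fixed under our conditioning. If (15) holds for $y'$, then $\langle y',2Kv_j\rangle\le|y'|/4\le\sigma_B(y')$ for all $j>t$. Hence $\max_{B_K}\Lambda=\max_{B_t}\Lambda$. Weak duality gives $\sigma_{C_i}(y)\le\max_{B_K}\Lambda$. ∎

### 6.2 Nesting the stages

For $\tau=1,\dots,m$, take independent copies of this construction in $\mathbb R^{d-\tau+1}$, marked by a superscript $\tau$. Choose a linear isometry $O^\tau$ from $\mathbb R^{d-\tau}$ onto $(\nabla\ell^\tau)^\perp$, determined by the vectors of stage $\tau$. Define
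$$E^\tau(x)=x^{\circ,\tau}+\frac{O^\tau x}{16K^2},\qquad F_i^{m+1}=\{0\},\qquad F_i^\tau=\operatorname{conv}\big(D_i^\tau\cup E^\tau(F_i^{\tau+1})\big).$$
Since $E^\tau(2KB)\subseteq x^{\circ,\tau}+\gamma B$, Lemma 6 and downward induction give
$$D_i^\tau\subseteq F_i^\tau\subseteq C_i^\tau\subseteq2KB. \tag{16}$$

The instance is the pair $F_1^1,F_2^1$. Both sets contain $E^1\circ\dots\circ E^m(0)$. So (2) has a solution with $\lambda^*=0$, and $R=d$ is a valid bound.

**Lemma 8.** *If $x$ is within distance $\eta$ of both $F_1^\tau$ and $F_2^\tau$, then it is within $33K^{3/2}\eta$ of both sets $E^\tau(F_i^{\tau+1})$. Consequently, $16K^2(O^\tau)^\top(x-x^{\circ,\tau})$ is within $d^2\eta$ of both sets $F_i^{\tau+1}$.*

*Proof.* Choose $x_i\in F_i^\tau$ within $\eta$ of $x$. Write $x_i=\theta_ia_i+(1-\theta_i)b_i$ with $\theta_i\in[0,1]$, $a_i\in D_i^\tau$ and $b_i\in E^\tau(F_i^{\tau+1})$. Since $\ell^\tau(b_i)=0$, Lemma 6 gives
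$$\tfrac14(\theta_1+\theta_2)\le\ell^\tau(x_2)-\ell^\tau(x_1)\le2\eta\sqrt K.$$
Hence $|x_i-b_i|\le4K\theta_i\le32K^{3/2}\eta$, which proves the first claim. The second follows from $528K^{7/2}\le d^2$. ∎

### 6.3 The algorithm does not learn the last vector

Fix the algorithm's random seed. Divide its $mL$ rounds into $m$ phases of $L$ rounds each.

Define an *ideal run* as follows. In round $l$ of phase $\tau$, put $t=2l-1$ for block $1$ and $t=2l$ for block $2$. Answer calls to block $i$ using the set $\widetilde F_i$ obtained from the recursion for $F_i^1$ by replacing $F_i^\tau$ with $C_i^\tau(t,t)$.

By induction, the calls in this round depend only on the earlier stages and on $v_1^\tau,\dots,v_{2l-2}^\tau$. An answer $x$ and its normal vector $y=w-Hx$ then depend only on the earlier stages and on $v_1^\tau,\dots,v_t^\tau$. Condition on these data.

Unrolling the recursion gives
$$F_i^1=\operatorname{conv}\big(X\cup E(F_i^\tau)\big),\qquad\widetilde F_i=\operatorname{conv}\big(X\cup E(C_i^\tau(t,t))\big).$$
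Here the compact set $X$, which may be empty, and the affine map $E$ are determined by the earlier stages. Thus $x$ is a convex combination of points of $X$ and one point $E(x')$ with $x'\in C_i^\tau(t,t)$.

Apply Lemma 7 to $x'$ and $(\nabla E)^\top y$, and use (16). With probability at least $1-2p_0$,
$$x\in F_i^1,\qquad\sigma_{F_i^1}(y)\le\sigma_{\widetilde F_i}(y)=\langle y,x\rangle.$$
By (14), $x$ is then the true answer. There are at most $q$ calls, so the ideal and true runs coincide with probability at least $1-2qp_0$.

It remains to bound the probability that the ideal output is successful. A successful output has primal part $(\hat x,\hat x)$, where $\hat x$ is within $\varepsilon d$ of both $F_1^1$ and $F_2^1$. Apply the affine maps of Lemma 8 for $\tau=1,\dots,m-1$ to $\hat x$, and call the result $\hat x^m$. By Lemma 8, success implies
$$|\hat x^m-x^{\circ,m}|\le d^{2m+1}\varepsilon\le\tfrac14.$$

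The vector $y=\hat x^m-\sum_{j<K}v_j^m$ depends only on the earlier stages and on $v_1^m,\dots,v_{K-1}^m$. Success forces $|y-\frac12v_K^m|\le\frac14$. Then $|y|\le\frac34$ and $\langle y,v_K^m\rangle\ge\frac14$, which violates (15). This has probability at most $p_0$.

So for every seed, the true run succeeds with probability at most $(2q+1)p_0\le\frac3{10}$ over the random instance. Averaging over seeds gives a fixed instance on which the success probability is below $\frac12$. Finally,
$$mL=\Omega\Big(\sqrt{\frac n{\log(nq)}}\ \frac{\log(1/\varepsilon)}{\log n}\Big).\qquad∎$$
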